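# Kahn's basis conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kahn conjectured in 1991 that from any $n\times n$ array of bases of a rank-$n$ matroid one can choose one element per cell so that every row and every column is a basis. The best previous result fills $(1/2-o(1))n$ rows with bases while keeping the columns independent. We fill any prescribed $n-O(\sqrt n\log^{3/2}n)$ rows. As a special case, in the setting of Rota's basis conjecture there are $n-O(\sqrt n\log^{3/2}n)$ disjoint transversal bases, and $n+O(\sqrt n\log^{3/2}n)$ transversal bases cover all elements. Both bounds improve on the best known.

## 1. Introduction

Call a row or column of an array *independent* if its entries are distinct and form an independent set. Logarithms are natural.

**Kahn's basis conjecture** (see [15, 7]). *Let $B_{ij}$, $1\le i,j\le n$, be bases of a matroid of rank $n$. Then there are $b_{ij}\in B_{ij}$ such that every row and every column of $(b_{ij})$ is a basis.*

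For uniform matroids this is the Dinitz conjecture, proved by Galvin [12]. When $B_{ij}=B_j$ for all $i$, it is Rota's basis conjecture: any $n$ bases $B_1,\dots,B_n$, regarded as disjoint, can be repartitioned into $n$ *transversal bases*, meaning bases with one element from each $B_j$.

### Previous results

For Kahn's conjecture, the best general result is due to Bucić, Kwan, Pokrovskiy and Sudakov [7]. They fill $(1/2-o(1))n$ rows with bases so that the columns are independent.

More is known for Rota's conjecture.

- **Packing.** The guaranteed number of disjoint transversal bases rose from $\Omega(\sqrt n)$ [13] to $\Omega(n/\log n)$ [10] and then to $(1/2-o(1))n$ [6]. Pokrovskiy [18] found $n-O(n/\sqrt{\log n})$ disjoint independent partial transversals, each of size $n-O(n/\sqrt{\log n})$, and asked for a better error term. Montgomery and Sauermann [17] found $(1-o(1))n$ disjoint transversal bases.
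- **Covering.** Aharoni and Berger [3] covered all elements by $2n$ transversal bases. This was improved to $(1+o(1))n$ in [17], and to $n+O(n^{4/5}\log^{1/5}n)$ by Arndt, Moseley, Pruhs, Swamy and Zlatin [4].
- **Special ranks.** The conjecture holds for real vector spaces of dimension $p\pm1$, where $p$ is an odd prime [15, 11, 14].

### New results

Put
$$\Delta(n)=10^6\sqrt n\,(\log n)^{3/2}.$$
We have not optimized the constant. Our theorem allows a different matroid in every row and every column.

**Theorem 1.** *Let $n\ge2$ and $f$ be integers with $1\le f\le n-\Delta(n)$. Let $M_1,\dots,M_f$ and $N_1,\dots,N_n$ be matroids on a common finite ground set. For $i\in[f]$ and $j\in[n]$, let $B_{ij}$ be an $n$-element set independent in both $M_i$ and $N_j$. Then there are $b_{ij}\in B_{ij}$ such that each row $i$ is independent in $M_i$ and each column $j$ is independent in $N_j$.*

For $n\ge2$, let $n^+$ be the least positive integer with $n^+-\Delta(n^+)\ge n$. Then $n^+=n+O(\sqrt n\log^{3/2}n)$.

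**Corollary 2 (Kahn's conjecture, asymptotically).**

*(a) In the setting of Kahn's conjecture, prescribe any set of at most $n-\Delta(n)$ rows. There are representatives such that all $n$ rows are bases and, in every column, the entries in the prescribed rows are independent.*

*(b) From any $n\times n$ array of independent sets of size $n^+$ in a matroid, one can choose representatives so that all rows and all columns are independent.*

**Corollary 3 (Rota's conjecture).** *Any $n$ bases of a rank-$n$ matroid have at least $\lfloor n-\Delta(n)\rfloor$ disjoint transversal bases, and can be covered by $n^+$ transversal bases.*

| Quantity, for arbitrary matroids | Previous best | This paper |
|---|---|---|
| Rows in Kahn's conjecture | $(1/2-o(1))n$ [7] | $n-O(\sqrt n\log^{3/2}n)$ |
| Disjoint transversal bases | $n-o(n)$ [17] | $n-O(\sqrt n\log^{3/2}n)$ |
| Transversal bases in a cover | $n+O(n^{4/5}\log^{1/5}n)$ [4] | $n+O(\sqrt n\log^{3/2}n)$ |

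This settles the asymptotic form of Kahn's conjecture. We do not prove the exact conjectures of Kahn or Rota.

*Proof of the corollaries.* For 2(a), apply Theorem 1 to the prescribed rows. Fill each other row with a basis greedily, using the augmentation axiom.

For 2(b), append copies of the first column until there are $n^+$ columns. Apply Theorem 1 to this $n\times n^+$ array and discard the added columns.

For the packing statement in Corollary 3, take $B_{ij}=B_j$. For the covering statement, add a set $T$ of $n^+-n$ coloops to the matroid, and apply Theorem 1 to the $n\times n^+$ array $B_{ij}=B_i\cup T$. Row $i$ then lists all of $B_i\cup T$. After deleting the elements of $T$, the $n^+$ columns are independent partial transversals covering $B_1,\dots,B_n$. Each extends greedily to a transversal basis. ∎

### Method and credit

We build on the gain–loss analysis of Adamczyk, Arndt, Moseley, Pruhs and Zlatin [1] for the contention resolution scheme of Adamczyk and Włodarczyk [2]. That scheme maintains independent sets through exchange maps, so that accepting an element removes at most one element from each maintained set. In [1], an exponential potential turns bounded one-step gains and losses, together with a comparison of their means, into a tail bound independent of the number of steps.

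We use this idea at two levels.

**Between rows** (Section 4), exchange maps in the column matroids maintain a list of usable elements in each unfilled cell. An exponential potential in the normalized number of survivors shows that every fixed set keeps nearly its fair share of elements.

**Within a row** (Section 3), we must sample a full transversal basis from lists of size about $d$. We need marginals at most $(1+o(1))/d$ and exponential tail bounds. The rounding in [1] loses a constant factor. Swap rounding [9], which also uses short exchanges, need not return a full basis. We instead construct a Markov chain on transversal bases whose steps change $O(\log n)$ elements, and apply a stationary form of the gain–loss argument.

Removing random common independent sets and taking a union bound over flats is the strategy of [4, 1]. Applying Rado's theorem to random sublists goes back to [10].

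## 2. Tools

We use four standard theorems.

**Exchange bijections** (Brualdi [5]). If $B$ and $X$ are bases of a matroid, there is a bijection $\varphi:B\to X$ such that $X-\varphi(e)+e$ is a basis for every $e\in B$.

**Rado's theorem** [19]. Sets $C_1,\dots,C_n$ in a matroid have an independent transversal if $\bigcup_{j\in J}C_j$ has rank at least $|J|$ for every $J\subseteq[n]$.

**Edmonds' theorem** (see [20, Chapter 41]). A vector in the base polytopes of two matroids is a convex combination of indicator vectors of common bases.

**Cheeger's inequality** [21]. Let $S$ be a symmetric stochastic $n\times n$ matrix, and write $S(J,J')=\sum_{j\in J,k\in J'}S(j,k)$. Suppose $S(J,[n]\setminus J)\ge h|J|$ whenever $|J|\le n/2$, where $h>0$. Then $\langle v,Sv\rangle\le(1-h^2/2)\|v\|^2$ for every $v$ orthogonal to the all-ones vector.

The next lemma is Karger's contraction argument [16]. We include the proof.

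**Lemma 4.** *Suppose a matroid of rank $n\ge2$ has at most $n^2$ elements and contains $k\ge1$ disjoint bases. For every positive integer $\alpha$, at most $n^{4\alpha}$ flats have a complement of size at most $\alpha k$.*

*Proof.* Start with the flat $\operatorname{cl}(\emptyset)$. While the current flat has corank greater than $\alpha$, add a uniformly random element outside it and take the closure. Finally, output a uniformly random flat containing the current one. There are at most $(n^2+1)^\alpha$ choices in this last step, since each is generated by at most $\alpha$ further elements.

Fix a flat $F$ whose complement has size at most $\alpha k$. A flat of corank $s$ omits at least $ks$ elements. So the current flat stays inside $F$ throughout with probability at least
$$\prod_{s=\alpha+1}^n(1-\alpha/s)\ge n^{-\alpha}.$$
Here the product is $1/\binom n\alpha$ if $\alpha<n$, and is empty otherwise. Hence $F$ is output with probability at least $(n(n^2+1))^{-\alpha}\ge n^{-4\alpha}$. These events are disjoint for different $F$. ∎

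The following is a stationary analogue of the gain–loss theorem of [1]. The chord bounds are as in [1], and the last step follows Chatterjee's use of Stein's method [8].

**Lemma 5 (stationary gain–loss bound).** *Let $H,H',G^+,G^-$ be random variables on a finite probability space. Suppose $H'=H+G^+-G^-$ has the same distribution as $H$. Suppose also that, for constants $L,\gamma>0$ and $\mu\ge0$,*
$$0\le G^+,G^-\le L,\qquad \mathbb E[G^+\mid H]\le\gamma\mu,\qquad \mathbb E[G^-\mid H]\ge\gamma H.$$
*Then $\mathbb E\exp(\theta H)\le\exp\big(\theta\mu(1+\theta L)\big)$ for $0<\theta\le1/L$.*

*Proof.* For $\theta>0$ put $a=(e^{\theta L}-1)/L$ and $b=(1-e^{-\theta L})/L$. By convexity,
$$e^{\theta G^+}e^{-\theta G^-}\le(1+aG^+)(1-bG^-)\le1+aG^+-bG^-.$$
Therefore
$$\mathbb Ee^{\theta H}=\mathbb Ee^{\theta H'}\le\mathbb E\big[e^{\theta H}\big(1+\gamma(a\mu-bH)\big)\big].$$
Since $a/b=e^{\theta L}$, this says that $\frac{d}{d\theta}\log\mathbb Ee^{\theta H}\le\mu e^{\theta L}$. Integrating from $0$ gives $\log\mathbb Ee^{\theta H}\le\mu(e^{\theta L}-1)/L$. Finally, $e^z-1\le z+z^2$ for $z\in[0,1]$. ∎

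### Parameters

The hypothesis of Theorem 1 gives $\Delta(n)<n$, and so $n>10^{11}$. We assume this from now on. Set
$$W=500\sqrt n\,(\log n)^{3/2}=\frac{\Delta(n)}{2000},\qquad \eta=\frac Wn,\qquad L=\lfloor7000\log n\rfloor,\qquad \Theta=\frac{32\log n}{\eta}.$$
Then
$$\frac3n\le\eta\le\frac1{2000},\qquad \eta W\ge1,\qquad L-1\ge6400\log n,\qquad \Theta L\le448\sqrt{n\log n}\le\frac W{\log n}.\tag{1}$$

## 3. Sampling one row

In this section $M$ is a rank-$n$ matroid whose ground set $E$ is the disjoint union of bases $B_1,\dots,B_n$. For $C\subseteq E$ and $J\subseteq[n]$, write
$$B_J=\bigcup_{j\in J}B_j,\qquad C_j=C\cap B_j,\qquad C_J=C\cap B_J.$$

For every basis $X$ of $M$, fix once and for all a map $\varphi_X:E\to X$ whose restriction to each $B_j$ is an exchange bijection $B_j\to X$. **These maps do not depend on $C$.** For $K\subseteq X$ put
$$A_X(J,K)=\{e\in B_J:\varphi_X(e)\in K\},\qquad c_X(J,K)=|C\cap A_X(J,K)|.$$
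Note that $|A_X(J,K)|=|J||K|$.

**Definition.** For real $d>0$, the set $C\subseteq E$ is *$d$-rich* if the following hold.

- **(R0)** All the $C_j$ have the same size $m$, and $d+2W\le m\le1.1d$.
- **(R1)** For every flat $F$ and every $J\subseteq[n]$ with $|J|\ge n/2$,
$$\frac{|C_J\setminus F|}{d}\ge(1-\eta)\frac{|B_J\setminus F|}{n}-\eta(n-|J|).$$
- **(R2)** For every basis $X$, every $J\subseteq[n]$ and every $K\subseteq X$,
$$\frac{c_X(J,K)}d\ge\frac{|J||K|}n-W.$$

Both (R1) and (R2) are lower bounds on $|C\cap A|$ for sets $A$ fixed in advance. This is why lower-tail estimates will suffice in Section 4.

**Proposition 6.** *If $C$ is $d$-rich, there is a random transversal basis $X\subseteq C$ such that, for every $A\subseteq C$ and $0<\theta\le1/L$,*
$$\mathbb E\exp\big(\theta|X\cap A|\big)\le\exp\Big(\theta|A|\,\frac{1+30\eta+2\theta L}{d}\Big).$$

For the rest of the section, fix a $d$-rich set $C$. Condition (R0) gives $d\ge20W$. Put
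$$D=(1-24\eta)d\ge0.98d,\qquad q=\lceil d/5\rceil\le0.21d.$$

### 3.1 A balanced system of exchanges

Fix a basis $X$ of $M$. For now, $X$ need not be transversal or contained in $C$. Write $\varphi=\varphi_X$ and $c=c_X$.

For $e\in E$ and $x\in X$, write $e\sim x$ if $X-x+e$ is a basis. Thus $e\sim\varphi(e)$, and an element of $X$ is related only to itself. For $K\subseteq X$ we have
$$\Gamma(K):=\{e:e\sim x\text{ for some }x\in K\}=E\setminus\operatorname{cl}(X\setminus K).\tag{2}$$
Indeed, an element $e\notin X$ lies in either set exactly when its fundamental circuit meets $K$. An element of $X$ lies in either set exactly when it lies in $K$.

**Lemma 7.** *For all $J\subseteq[n]$ and $K\subseteq X$,*
$$\max\Big\{c(J,K),\ \sum_{j\in J}\min\big(q,|C_j\cap\Gamma(K)|\big)\Big\}\ge D\,(|J|+|K|-n).$$

*Proof.* We may assume $|J|+|K|>n$. Denote the displayed sum by $\Sigma$.

*Case 1: $|K|\le n/12$.* Put $s=|K|$ and $u=n-|J|$, so $u<s$. We show $\Sigma\ge D(s-u)$. Let $z$ be the number of $j\in J$ with $|C_j\cap\Gamma(K)|\ge q$, and let $J'$ consist of the other indices in $J$.

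If $z\ge5s$, then $\Sigma\ge ds$ and we are done. Otherwise $n-|J'|=u+z<6s\le n/2$. The flat $F=\operatorname{cl}(X\setminus K)$ has rank $n-s$, so each $B_j$ has at least $s$ elements outside $F$. By (2) and (R1),
$$\frac\Sigma d\ge\frac z5+(1-\eta)\frac{|J'|s}n-6\eta s\ge\frac{|J|s}n-7\eta s=(1-7\eta)s-\frac sn\,u\ge(1-24\eta)(s-u).$$
The second and last inequalities use $s/n\le1/12$.

*Case 2: $|J|\le n/12$.* Put $r=n-|K|$, so that $|J|+|K|-n=|J|-r$. If $r\le2W$, then injectivity of $\varphi$ on each $C_j$ and (R0) give $c(J,K)\ge|J|(m-r)\ge d|J|$. If $r>2W$, then (R2) gives
$$\frac{c(J,K)}d\ge|J|-\frac{|J|r}n-W\ge|J|-\frac r{12}-\frac r2\ge|J|-r.$$

*Case 3: $|J|,|K|>n/12$.* One of the two sizes exceeds $n/2$, so $|J||K|/n\ge n/24$. Hence $W\le24\eta|J||K|/n$, and (R2) gives $c(J,K)\ge D|J||K|/n$. Finally, $|J||K|/n\ge|J|+|K|-n$ because $(n-|J|)(n-|K|)\ge0$. ∎

**Lemma 8.** *There are weights $w(e,x)\ge0$ for $e\in C$ and $x\in X$, vanishing unless $e\sim x$, such that:*

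1. *$\sum_xw(e,x)\le1$ for every $e\in C$;*
2. *$\sum_{e\in C_j}\sum_{x\ne\varphi(e)}w(e,x)\le q$ for every $j$;*
3. *$\sum_{e\in C_j}\sum_xw(e,x)=D$ for every $j$, and $\sum_{e\in C}w(e,x)=D$ for every $x\in X$.*

*Proof.* Let $\mathcal P$ be the polytope of nonnegative weights, supported on pairs $e\sim x$, that satisfy conditions 1 and 2. Map each $w\in\mathcal P$ to the vector of the $2n$ sums in condition 3. The image is compact and convex, and we must show that it contains $(D,\dots,D)$.

By the separation theorem, it suffices to find, for each $\alpha\in\mathbb R^n$ and $\beta\in\mathbb R^X$, some $w\in\mathcal P$ with
$$\sum_j\sum_{e\in C_j}\sum_xw(e,x)(\beta_x-\alpha_j)\ge D\Big(\sum_x\beta_x-\sum_j\alpha_j\Big).\tag{3}$$

For $e\in C$, let $x^*(e)$ maximize $\beta_x$ over all $x$ with $e\sim x$. In each $C_j$, select $q$ elements with the largest values of $\beta_{x^*(e)}$. Put $\tau(e)=x^*(e)$ for selected elements and $\tau(e)=\varphi(e)$ for the others. For $e\in C_j$, set $w(e,\tau(e))=1$ if $\beta_{\tau(e)}>\alpha_j$. Set all other weights to zero. Then $w\in\mathcal P$.

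For real $t$, let $J_t=\{j:\alpha_j\le t\}$ and $K_t=\{x:\beta_x>t\}$. The left side of (3) equals
$$\sum_j\sum_{e\in C_j}\max(0,\beta_{\tau(e)}-\alpha_j)=\int_{\mathbb R}\big|\{e\in C_{J_t}:\tau(e)\in K_t\}\big|\,dt.$$
We bound the integrand in two ways.

- Since $\beta_{\tau(e)}\ge\beta_{\varphi(e)}$ for all $e$, it is at least $c(J_t,K_t)$.
- We have $e\in\Gamma(K_t)$ exactly when $\beta_{x^*(e)}>t$, and such elements are selected first. So it is at least $\sum_{j\in J_t}\min(q,|C_j\cap\Gamma(K_t)|)$.

By Lemma 7, the integrand is at least $D(|J_t|+|K_t|-n)$. Since
$$\int_{\mathbb R}(|J_t|+|K_t|-n)\,dt=\int_{\mathbb R}\big(|\{x:\beta_x>t\}|-|\{j:\alpha_j>t\}|\big)\,dt=\sum_x\beta_x-\sum_j\alpha_j,$$
inequality (3) follows. ∎

**Lemma 9.** *The set $C$ contains a transversal basis.*

*Proof.* Given $J\subseteq[n]$, take a maximal independent subset $Y$ of $C_J$ and extend it to a basis $X$ of $M$. Apply Lemma 8 to this $X$. By (2), if $e\in C_J$ and $e\sim x$, then $x\in Y$. Condition 3 therefore gives $D|J|\le D|Y|$. So $C_J$ has rank at least $|J|$, and Rado's theorem applies. ∎

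### 3.2 A step that changes few elements

**Lemma 10.** *Put $\gamma=(1-\eta)(D-1)/(2nD)$. For every transversal basis $X\subseteq C$ there is a random transversal basis $X'\subseteq C$ such that $|X'\setminus X|\le L$ always, and*
$$\Pr(x\notin X')\ge\gamma\quad(x\in X),\qquad\Pr(e\in X')\le\gamma\,\frac{1+30\eta}d\quad(e\in C\setminus X).$$

*Proof.* Write $X=\{x_1,\dots,x_n\}$ with $x_j\in C_j$, and put $X_J=\{x_j:j\in J\}$. Take $w$ from Lemma 8 and define
$$P(j,k)=\frac1D\sum_{e\in C_j}w(e,x_k).$$
By condition 3, the matrix $P$ is doubly stochastic.

*Step 1: expansion.* Let $|J|\le n/2$. Conditions 1 and 2 give
$$D\cdot P(J,J)\le q|J|+c(J,X_J).$$
If $|J|\le d/2$, then $c(J,X_J)\le|J|^2\le0.5d|J|$. Otherwise $|J|>d/2\ge10W$, and (R0) and (R2) give
$$c(J,X_J)=m|J|-c(J,X\setminus X_J)\le1.1d|J|-d\big(|J|/2-W\big)\le0.7d|J|.$$
In both cases $P(J,J)\le(0.91/0.98)|J|\le0.95|J|$.

The symmetric stochastic matrix $S=(P+P^{\mathsf T})/2$ has $S(J,J)=P(J,J)$. It therefore satisfies the hypothesis of Cheeger's inequality with $h=1/20$.

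*Step 2: mixing.* Let $Q=(I+P)/2$. Since $P$ is doubly stochastic, $\|Pv\|\le\|v\|$ for all $v$. For $v$ orthogonal to the all-ones vector, this gives
$$\|Qv\|^2\le\tfrac12\|v\|^2+\tfrac12\langle v,Sv\rangle\le\Big(1-\frac1{1600}\Big)\|v\|^2.$$
The matrix $Q$ fixes the all-ones vector and preserves its orthogonal complement. So by (1), for all $j,k$ and all $\ell\ge L-1$,
$$\Big|Q^\ell(k,j)-\frac1n\Big|\le\exp(-\ell/3200)\le\frac1{n^2}.\tag{4}$$

*Step 3: a random closed walk.* Form a directed multigraph on $[n]$ in which each arc $a$ has a weight $\omega(a)$ and carries a basis $X^a\subseteq C$. There are two kinds of arcs.

- For each $e\in C_j$ and each $k$ with $e\sim x_k$, there is an arc from $j$ to $k$. It has weight $w(e,x_k)/(2D)$ and carries $X-x_k+e$.
- At each vertex there is an additional loop. It has weight $1/2$ and carries $X$.

The total weight of the arcs from $j$ to $k$ is $Q(j,k)$.

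Choose a closed walk $(a_1,\dots,a_L)$ with probability proportional to $\prod_\ell\omega(a_\ell)$. Vertices and arcs may repeat. For any position $\ell$ and any arc $a$ from $j$ to $k$,
$$\Pr(a_\ell=a)=\frac{\omega(a)\,Q^{L-1}(k,j)}{\operatorname{tr}Q^L}\in\Big[(1-\eta)\frac{\omega(a)}n,\ (1+\eta)\frac{\omega(a)}n\Big],\tag{5}$$
by (4) and $\eta\ge3/n$.

*Step 4: from the walk to a basis.* The exchanges along the walk need not be simultaneously feasible, so we average them. Put
$$y=\frac1L\sum_{\ell=1}^L\mathbf 1_{X^{a_\ell}}.$$
This vector lies in the base polytope of the restriction $M|C$.

For an arc $a$ from $j$ to $k$ and any $i\in[n]$,
$$|X^a\cap C_i|=1+\mathbf 1_{i=j}-\mathbf 1_{i=k}.$$
The walk is closed, so $\sum_{e\in C_i}y(e)=1$ for every $i$. Thus $y$ also lies in the base polytope of the partition matroid with parts $C_1,\dots,C_n$.

By Edmonds' theorem, given the walk we can choose a random transversal basis $X'\subseteq C$ whose indicator vector has mean $y$. The support of $y$ has at most $L$ elements outside $X$, so $|X'\setminus X|\le L$.

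*Step 5: marginals.* For $e\in C\setminus X$, the arcs whose basis contains $e$ have total weight at most $1/(2D)$. For $x\in X$, the arcs whose basis omits $x$ have total weight $(D-w(x,x))/(2D)\ge(D-1)/(2D)$. By (5),
$$\Pr(e\in X')=\mathbb E\,y(e)\le\frac{1+\eta}{2nD},\qquad\Pr(x\notin X')=1-\mathbb E\,y(x)\ge\gamma.$$
Since $\eta d\ge1$, we have $D-1\ge(1-25\eta)d$. Hence
$$\frac{1+\eta}{2nD\gamma}=\frac{1+\eta}{(1-\eta)(D-1)}\le\frac{1+\eta}{(1-26\eta)d}\le\frac{1+30\eta}d,$$
where the last step uses $\eta\le1/2000$. ∎

*Proof of Proposition 6.* Lemma 10 defines a Markov chain on the transversal bases contained in $C$. This state space is finite, and it is nonempty by Lemma 9. So the chain has a stationary distribution. Let $X$ have any such distribution, and let $X'$ be the next state.

For $A\subseteq C$, put
$$H=|A\cap X|,\qquad H'=|A\cap X'|,\qquad G^+=|A\cap(X'\setminus X)|,\qquad G^-=|A\cap(X\setminus X')|.$$
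We have $|X\setminus X'|=|X'\setminus X|\le L$. Summing the bounds of Lemma 10 over $A$ gives $\mathbb E[G^-\mid X]\ge\gamma H$ and $\mathbb E[G^+\mid X]\le\gamma\mu$, where $\mu=(1+30\eta)|A|/d$. Apply Lemma 5, and use $(1+30\eta)(1+\theta L)\le1+30\eta+2\theta L$. ∎

## 4. Proof of Theorem 1

### 4.1 Setup

Replace each $b\in B_{ij}$ by a labelled copy $(i,j,b)$, so that the sets $B_{ij}$ become pairwise disjoint. Replace $M_i$ by the following matroid on $E_i=\bigcup_jB_{ij}$: a set is independent if it has at most $n$ members and their underlying elements are distinct and independent in the original $M_i$. This is a matroid, obtained by restriction, parallel extension and truncation. Modify each $N_j$ in the same way on $\bigcup_iB_{ij}$.

A solution of the new instance gives a solution of the original one. Each $B_{ij}$ is now a basis of both $M_i$ and $N_j$.

For each $i$, fix the maps $\varphi_X$ of Section 3 for $M_i$ and its bases $B_{i1},\dots,B_{in}$. We do this before making any random choices. Richness of a subset of $E_i$ refers to these data.

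Define deterministic numbers $d_0,\dots,d_{f-1}$ by
$$d_0=n-2W,\qquad d_{t+1}=d_t-1-30\eta-\frac{4W}{d_t\log n}.\tag{6}$$
We claim that
$$n-t-36W\le d_t\le n-t-2W\qquad(0\le t<f).\tag{7}$$
Since $n-t\ge\Delta(n)=2000W$, the claim implies $d_t\ge1964W$.

Suppose (7) holds for all indices below $t$. Then $d_0,\dots,d_{t-1}$ lie in $[2,n]$ and decrease by at least $1$ at each step. Thus $\sum_{s<t}1/d_s\le\int_1^ndx/x=\log n$. Summing (6) gives
$$0\le(n-t-2W)-d_t\le30\eta t+4W\le34W,$$
which proves (7) by induction. In particular,
$$d_t+2W\le n-t\le1.1d_t\quad(t<f),\qquad d_{t+1}\ge d_t/2\quad(t<f-1).\tag{8}$$

### 4.2 The process

We fill the rows in order. After $t$ rows, let $I_j^t=\{b_{1j},\dots,b_{tj}\}$. For all $i>t$ and $j\in[n]$ we maintain a list $C_{ij}^t\subseteq B_{ij}$ such that
$$|C_{ij}^t|=n-t\qquad\text{and}\qquad I_j^t\cup C_{ij}^t\text{ is a basis of }N_j.\tag{9}$$
Initially $C_{ij}^0=B_{ij}$. Write $C_i^t=\bigcup_jC_{ij}^t$.

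For $t=0,\dots,f-1$, treat row $t+1$ as follows.

1. If $C_{t+1}^t$ is not $d_t$-rich, stop and declare failure.
2. For each $i>t+1$ and each $j$, the sets $C_{t+1,j}^t$ and $C_{ij}^t$ are bases of the contraction $N_j/I_j^t$. Choose an exchange bijection $\pi_{ij}:C_{t+1,j}^t\to C_{ij}^t$ in this contraction.
3. Using fresh randomness, draw a transversal basis $X\subseteq C_{t+1}^t$ of $M_{t+1}$ as in Proposition 6. Let $b_{t+1,j}$ be its element in $B_{t+1,j}$.
4. For each $i>t+1$ and each $j$, set $C_{ij}^{t+1}=C_{ij}^t-\pi_{ij}(b_{t+1,j})$.

The exchange property preserves (9). Each filled row is independent by step 3. Each column stays independent by (9), because $b_{t+1,j}\in C_{t+1,j}^t$. It remains to show that with positive probability the process never fails.

Let $\mathcal E_t$ be the event that rows $1,\dots,t$ have been filled.

**Lemma 11.** *Fix $i\in[f]$, a set $A\subseteq E_i$, and $\lambda\ge0$. Then*
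$$\Pr\Big(\mathcal E_{i-1}\text{ holds and }\ \frac{|A\cap C_i^{i-1}|}{d_{i-1}}<\frac{|A|}n-\lambda\Big)\le\exp(-\Theta\lambda).$$

*Proof.* For $0\le t\le i-1$, on the event $\mathcal E_t$ put
$$Z_t=|A\cap C_i^t|,\qquad\Phi_t=\exp(-\Theta Z_t/d_t).$$
Put $\Phi_t=0$ outside $\mathcal E_t$. We show that $\Phi_t$ is a supermartingale.

Let $t\le i-2$, and condition on the history before row $t+1$ is drawn, including the bijections in step 2. If the process has failed, then $\Phi_{t+1}=0\le\Phi_t$. Otherwise the set
$$A'=\bigcup_j\pi_{ij}^{-1}(A\cap C_{ij}^t)\subseteq C_{t+1}^t$$
is determined by the history. Because the $\pi_{ij}$ are bijections,
$$|A'|=Z_t\qquad\text{and}\qquad Z_{t+1}=Z_t-|X\cap A'|.$$

Take $\theta=\Theta/d_{t+1}$. By (1) and (8), $\theta L\le2W/(d_t\log n)\le1$. By (6),
$$\frac{1+30\eta+2\theta L}{d_t}\le1-\frac{d_{t+1}}{d_t}.$$
Proposition 6 now gives
$$\mathbb E[\Phi_{t+1}\mid\text{history}]\le\exp\Big(-\theta Z_t+\theta Z_t\Big(1-\frac{d_{t+1}}{d_t}\Big)\Big)=\exp(-\Theta Z_t/d_t)=\Phi_t.$$

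Since $d_0\le n$, it follows that $\mathbb E\Phi_{i-1}\le\Phi_0\le\exp(-\Theta|A|/n)$. On the event in the statement, $\Phi_{i-1}>\exp(-\Theta|A|/n+\Theta\lambda)$. Markov's inequality completes the proof. ∎

### 4.3 The union bound

The process fails at row $i$ exactly when $\mathcal E_{i-1}$ holds and $C_i^{i-1}$ is not $d_{i-1}$-rich. We treat the three conditions in turn, using $\Theta\eta=32\log n$.

**Condition (R0)** always holds, by (8) and (9).

**Condition (R2).** The matroid $M_i$ has at most $n^{2n}$ bases, so there are at most $n^{2n}4^n\le n^{4n}$ triples $(X,J,K)$. For each triple, apply Lemma 11 to the fixed set $A_X(J,K)$ with $\lambda=W=\eta n$. The probability that (R2) is violated at row $i$ is at most
$$n^{4n}\cdot n^{-32n}\le n^{-4}.$$

**Condition (R1).** Fix $J$ with $|J|\ge n/2$. The inequality in (R1) depends on $F$ only through
$$A=\Big(\bigcup_{j\in J}B_{ij}\Big)\setminus F,$$
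and it is trivial if $A$ is empty. If $A$ is nonempty, then $F$ is a proper flat and omits an element of every basis. So $|A|\ge|J|$, and the positive integer $\alpha=\lceil|A|/|J|\rceil$ satisfies
$$\alpha\le2|A|/|J|\le4|A|/n.$$
Apply Lemma 11 with $\lambda=\eta(|A|/n+n-|J|)$. The pair $(J,A)$ violates (R1) with probability at most
$$n^{-32|A|/n}\,n^{-32(n-|J|)}\le n^{-8\alpha}\,n^{-32(n-|J|)}.$$

The set $A$ is the complement of a flat in the restriction of $M_i$ to $\bigcup_{j\in J}B_{ij}$. This restriction has $|J|$ disjoint bases, so by Lemma 4 at most $n^{4\alpha}$ sets $A$ have a given value of $\alpha$. The probability that (R1) is violated at row $i$ is therefore at most
$$\sum_{J\subseteq[n]}n^{-32(n-|J|)}\sum_{\alpha\ge1}n^{-4\alpha}\le(1+n^{-32})^n\cdot2n^{-4}\le4n^{-4}.$$

Summing over the $f\le n$ rows, the process fails with probability at most $5n^{-3}<1$. Some outcome therefore fills all $f$ rows, with every row and every column independent. This proves Theorem 1. ∎
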